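\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\cyc}{\mathrm{cyc}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ob}{\mathrm{Ob}}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fG}{\mathfrak G}\newcommand{\sL}{\mathsf L}\newcommand{\sll}{\mathsf l}
\newcommand{\bT}{\overline T}\newcommand{\bS}{\overline S}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\ee}{\mathbf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
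\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Almost all false Tate curve extensions]{Selmer groups and Mordell--Weil groups over almost all false Tate curve extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $p\ge5$ and let $A$ be an abelian variety over a number field $K\supset\mu_p$, ordinary at $p$, with large image modulo $p$ and Tamagawa numbers prime to $p$. We prove that
$A(K(\mu_{p^\infty},a^{1/p^\infty}))=A(K(\mu_{p^\infty}))$ for almost all $a\in K$. For elliptic curves over $\Q$ and abelian $K$, this extends the finite generation theorem of Kato and Rohrlich to almost all false Tate curve extensions. The result follows from the simultaneous vanishing of the Selmer groups of all non-cyclotomic Artin twists, which we prove for a class of symplectic Galois representations. No conjecture on $\mu$-invariants, on $\mathfrak M_H(G)$ or on Tate--Shafarevich groups is assumed.
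\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Throughout, $p\ge5$ is a prime and $K$ is a number field containing $\mu_p$. For $a\in K^\times$ put
\[
K_\cyc=K(\mu_{p^\infty}),\qquad K_\infty=K(\mu_{p^\infty},a^{1/p^\infty}).
\]
The false Tate curve extension $K_\infty/K$ is the basic example in the non-commutative Iwasawa theory of \cite{cfksv}. Jha and Ochiai \cite{jo} prove a control theorem and a functional equation for Selmer groups over such extensions. Their proof makes the Selmer groups of all finite layers finite by means of an auxiliary twist \cite{joz}. The arithmetic question behind this theory is what happens \emph{without} the twist: for which Artin representations of $\Gal(K_\infty/K)$ is the Selmer group infinite, and how large is the Mordell--Weil group over $K_\infty$? For an elliptic curve over $\Q$ and the cyclotomic tower, Kato \cite{kato} and Rohrlich \cite{ro} answered this with an Euler system and the non-vanishing of $L$-values. Neither tool is available in the false Tate tower. We answer the question there for almost all $a$.

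Let $\mathcal E_k=(\mathcal O_K^\times)^{p^k}$. A set $\mathcal A\subset\mathcal O_K\setminus\{0\}$ is \emph{negligible} if for every $\epsilon>0$ there is a $k$ such that the $\mathcal E_k$-orbits meeting $\mathcal A$ have upper density at most $\epsilon$ among all $\mathcal E_k$-orbits in $\mathcal O_K\setminus\{0\}$, ordered by norm. \emph{Almost all} means all outside a negligible set. Thus we use natural density for the ideal $(a)$ and average over its generators.

\begin{theorem}[{\bf Vanishing of Selmer groups}]\label{main}
Let $T$ be a $\Z_p$-representation of $G_K$ satisfying the conditions of Definition \ref{cond}, and let $V=T\otimes\Q_p$. For almost all $a$, we have
\[
H^1_f(K,V\otimes\rho)=0
\]
for every irreducible Artin representation $\rho$ of $\Gal(K_\infty/K)$ which does not factor through $\Gal(K_\cyc/K)$.
\end{theorem}

\begin{theorem}[{\bf Mordell--Weil groups}]\label{mw}
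Let $A/K$ be an abelian variety with good ordinary reduction above $p$ and with Tamagawa numbers prime to $p$. Assume that $A[p]$ is absolutely irreducible, and that the image of $G_K$ in $\mathrm{Aut}\,A[p]$ contains $-1$ and has no quotient of order $p$. Then the following hold for almost all $a$.
\begin{enumerate}
\item For every finite Galois extension $F/K$ in $K_\infty$, the $p^\infty$-Selmer groups of $A$ over $F$ and over $F\cap K_\cyc$ have the same corank.
\item $A(K_\infty)=A(K_\cyc)$, and $A(K(a^{1/p^n}))=A(K)$ for all $n$.
\end{enumerate}
\end{theorem}

\begin{corollary}[{\bf Finite generation}]\label{fg}
Let $E/\Q$ be an elliptic curve with good ordinary reduction at $p$, and let $K\supset\mu_p$ be abelian over $\Q$. Assume that $E[p]$ is absolutely irreducible over $K$ and that the Tamagawa numbers of $E/K$ are prime to $p$. Then $E(K(\mu_{p^\infty},a^{1/p^\infty}))$ is finitely generated for almost all $a$.
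\end{corollary}

For a non-CM curve and $K=\Q(\mu_p)$, the hypotheses hold at all but finitely many ordinary primes. They hold, for instance, for $X_1(11)$ and $p=7$.

\begin{rem}[Earlier work]
Hachimori and Venjakob \cite{hv} bound the rank over the $n$-th layer by $O(p^n)$ when the dual Selmer group over $K_\infty$ is torsion. See \cite{hl,ray} for refinements and \cite{klr} for statistics. Ranks throughout the tower have been determined when this module is very small \cite{hv,cfks,dt}. It is not small for typical $a$: by the Kida-type formula of \cite{hv}, its rank over $\Z_p[[\Gal(K_\infty/K_\cyc)]]$, when defined, grows with the number of primes dividing $a$ at which the reduction has a point of order $p$. Smith \cite{sm} controls Selmer coranks for almost all twists of one fixed degree. Theorem \ref{main} treats infinitely many twists, of unbounded dimension, with a single exceptional set.

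An exceptional set is unavoidable, since root numbers force the Selmer corank to be unbounded for suitable $E/\Q$ and $a\in\Q$ \cite{cfks}. Our theorems say nothing about an individual $a$, or about rational $a$.
\end{rem}

\begin{rem}[The method]
A countable union of negligible sets need not be negligible, so the representations $\rho$ cannot be treated one at a time. We realize them on lattices in $\Q_p(\mu_{p^m})$. Short subquotients of these lattices do not depend on $m$, and they repeat periodically along the lattice by a lemma of Sen \cite{sen}. Each time the period makes a Selmer group coincide with its dual, a Cassels--Tate pairing kills it with good probability. These coincidences occur faster than the period grows. As a result, the vanishing for all $\rho$ is certified by a small part of the tower.

The plan of proving equidistribution of Cassels--Tate pairings by taking differences along a grid of twists, and of expressing those differences through Frobenius elements, is Smith's \cite{sm}. Our version, proved from scratch, varies only silent primes in the sense of Mazur and Rubin \cite{mr}. The analytic input follows ideas of Duke--Kowalski \cite{dk}, Thorner--Zaman \cite{tz} and Lemke Oliver--Smith \cite{los}.
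\end{rem}

\noindent{\bf Outline of the paper:}
Section \ref{s1} fixes the hypotheses. Section \ref{s2} introduces the lattices and proves the periodicity. Section \ref{s3} contains the analytic estimate, and Section \ref{s4} the equidistribution theorem. The main results are proved in Section \ref{s5}.

\medskip
\noindent{\bf Notation:}
$|\fa|$ is the norm of an ideal, $\ee(x)=e^{2\pi ix}$, and $M^\vee=\mathrm{Hom}(M,\Q/\Z)$. We identify $\Z/p^k$ with $p^{-k}\Z/\Z$, and we fix a generator of $\Z_p(1)$. For a large real number $X$ put
\[
\sL=\log X,\qquad \sll=\log\log X,\qquad \nu=\lfloor\log\log\log X\rfloor .
\]
Implied constants never depend on $X$.

\section{Setting}\label{s1}

\begin{defn}\label{cond}
Let $T$ be a free $\Z_p$-module of rank $r$ with a continuous action of $G_K$, unramified outside a finite set. Put $\bT=T/pT$. We impose the following conditions.
\begin{enumerate}
\item[(Sym)] There is a perfect alternating equivariant pairing $T\times T\to\Z_p(1)$.
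\item[(Pan)] For $v\mid p$ we are given a $G_v$-stable direct summand $T_v^+$ equal to its own annihilator.
\item[(Loc)] For $v\nmid p$, no open subgroup of $G_v$ fixes a non-zero vector of $V$.
\item[(Tam)] For $v\nmid p$, the torsion of $H^1(I_v,T)$ has no non-zero $G_v$-invariants.
\item[(Im)] $\bT$ is absolutely irreducible. The image of $G_K$ contains $-1$ and has no quotient of order $p$.
\end{enumerate}
\end{defn}

Put $T_v^+=0$ for $v\nmid p$, and $T^-_v=T/T_v^+$. For an Artin representation $\cV$, let $H^1_f(K_v,T\otimes\cV)$ be the image of $H^1(K_v,T_v^+\otimes\cV)$. These conditions define the Selmer group $H^1_f(K,T\otimes\cV)$. For $v\nmid p$ the whole of $H^1(K_v,T\otimes\cV)$ vanishes, by (Loc) and local duality, so we could equally take $T_v^+=T$. The conditions for $\cV$ and for its dual are orthogonal complements.

\begin{example}\label{ex}
(1) For $A$ as in Theorem \ref{mw}, the Tate module satisfies Definition \ref{cond}. Indeed, a Weil pairing scaled to be non-zero modulo $p$ is perfect, by irreducibility. We take for $T_v^+$ the Tate module of the formal group. The torsion of $H^1(I_v,T)$ is the $p$-part of the geometric component group. The local conditions are the usual Kummer conditions \cite{cg}.

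(2) For an elliptic curve, (Im) follows from absolute irreducibility. An absolutely irreducible subgroup of $\mathrm{SL}_2(\F_p)$ is either the whole group, or has even order prime to $p$.

(3) The self-dual twist of an ordinary newform of even weight and trivial character, at a prime of its coefficient field with completion $\Q_p$, is covered whenever (Im) and (Tam) hold.
\end{example}

A prime $q\nmid p$ is \emph{silent} if $T$ is unramified at $q$ and $\Fr_q=-1$ on $\bT$. Then $H^*(K_q,T\otimes M)=0$ for every finite $p$-primary $M$ on which $G_K$ acts through a $p$-group, by d\'evissage. Fix a finite set $\Sigma_0$ of primes containing those above $p$, those where $T$ ramifies, and one silent prime. Enlarge it so that no non-zero class of $H^1(K,\bT)$ unramified outside $\Sigma_0$ is locally trivial on $\Sigma_0$. This is possible by Chebotarev's theorem, since the central element $-1$ makes restriction to $K(\bT)$ injective.

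Let $\Gamma=\Gal(K_\cyc/K)$. Choose a generator $\gamma$ with $\chi_\cyc(\gamma)=u=1+p^s$. Let $\Gamma_v$ be the decomposition group at $v$. Put
\[
G=H\rtimes\Gamma,\quad H=h^{\Z_p},\quad \gamma h\gamma^{-1}=h^u,\qquad U=h-1,\quad Z=\gamma-1 .
\]
A Kummer cocycle of $a$ defines a homomorphism $G_K\to G$ cutting out $K_\infty$. Modulo $h^{p^k}$ and conjugation, it depends only on $a$ modulo $p^k$-th powers.

Fix integers $k\ge B\ge1$. For an integral ideal $\fa$, let $\Omega(\fa)$ be the set of classes in $K^\times/K^{\times p^k}$ whose divisor is $\fa$ modulo $p^k$. It is empty or a torsor under $\Omega(1)$, and $\Omega(1)$ contains $\mathcal O_K^\times/\mathcal E_k$ with index at most the class number. A pair $(\fa,a)$ with $a\in\Omega(\fa)$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] the squareful part of $\fa$ has norm at most $B$;
\item[(b)] for $v\mid p$, $a$ is not a $p^B$-th power in $K_v(\mu_{p^\infty})$;
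\item[(c)] $\fa$ has at most $\sll^2$ prime factors, and $[\Gamma:\Gamma_v]\le\sll^2$ for each non-silent $v\mid\fa$.
\end{enumerate}
An element $a\in\mathcal O_K$ is admissible if $((a),a)$ is.

Among the $\mathcal E_k$-orbits of norm at most $X$, the inadmissible ones have proportion $\le\epsilon+o(1)$ once $B$ is large, whatever $k\ge B$ is. For (a) this is clear. For (b), note that $H^1(\Gamma_v,\mu_{p^B})$ has bounded order. So the excluded subset of $\mathcal O_v$ has measure tending to $0$ with $B$, and the orbits are equidistributed in $\mathcal O_v$ by lattice point counting. For (c), use the normal order of the number of prime factors and the Brun--Titchmarsh bound: $\sum 1/|v|=o(1)$, summed over $|v|\le X$ with $[\Gamma:\Gamma_v]>\sll^2$.

Let $\Sigma_1$ be the union of $\Sigma_0$ and the primes of norm at most $B$. A prime outside $\Sigma_1$ divides an admissible $\fa$ at most once.

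\section{Periodicity of Selmer groups}\label{s2}

A \emph{type} is a triple $(m,j,\beta)$ with $0\le j<m$ and $0\le\beta<p^s$, where $p\nmid\beta$ if $j>0$. Put $w=p^j$. Let $\zeta$ have order $p^m$, let $\pi=\zeta-1$, and let $\sigma$ be the automorphism $\zeta\mapsto\zeta^u$. The group $G$ acts on $\cV=\Q_p(\zeta)$ by
\[
h(x)=\zeta^wx,\qquad\gamma(x)=\zeta^\beta\sigma(x).
\]

\begin{lemma}\label{types}
Every irreducible Artin representation $\rho$ of $G$ which is non-trivial on $H$ occurs in $\cV\otimes\overline\Q_p$ for some type.
\end{lemma}
\begin{proof}
The representation $\rho$ is induced from a character of some $H\Gamma^{p^f}$, of the form $h\mapsto\zeta_1\neq1$, $\gamma^{p^f}\mapsto\zeta_2^{p^f}$. Let $\zeta$ generate $\langle\zeta_1,\zeta_2\rangle$, of order $p^m$, and write $\zeta_1=\zeta^\alpha$, $\zeta_2=\zeta^{\beta'}$. Put $f'=\max(m-s,0)\ge f$ and define $\beta$ by $\beta(u^{p^{f'}}-1)/(u-1)=\beta'p^{f'}$. Let $h$ act on $\Q_p(\zeta)$ by $\zeta^\alpha$ and $\gamma$ by $\zeta^\beta\sigma$. After extending scalars, this contains the representation induced from the restriction of our character to $H\Gamma^{p^{f'}}$. Hence it contains $\rho$. One of $\alpha,\beta$ is a unit. Changing $\zeta$ makes $\alpha$ a power of $p$, and conjugating by a power of $\zeta$ changes $\beta$ by any multiple of $p^s$.
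\end{proof}

Put $\cL_t=\pi^t\Z_p[\zeta]$ and $N(t,\ell)=\cL_t/\cL_{t+\ell}$. An operator has \emph{shift} $c$ if it maps each $\cL_t$ onto $\cL_{t+c}$. Thus $p$ has shift $\varphi(p^m)\ge(p-1)w$, and $U$ has shift $w$. If $j>0$ then $Z$ has shift $1$. So $N(t,\ell)$ is uniserial, with trivial composition factors. The form $\mathrm{Tr}(x\bar y)$ is $G$-invariant. If $\mathfrak d$ is the valuation of the different, it gives
\begin{equation}\label{dual}
N(t,\ell)^\vee=N(-t-\ell-\mathfrak d,\ell).
\end{equation}

\begin{lemma}\label{per}
\begin{enumerate}
\item $\cL_t\cong\cL_{t+p^{m-1}}$.
\item If $\ell\le(p-1)w$, then $N(t,\ell)\cong N(t+1,\ell)$, and $p$ and $h^p-1$ kill this module.
\item If $\ell<p^{i+1}$ and $m\ge i+3$, then $N(t,\ell)\cong N(t+p^i,\ell)$.
\item If $0\le t\le t+\ell\le\varphi(p^m)$, then the $G$-module $N(t,\ell)$ is unchanged when $m$ increases.
\end{enumerate}
\end{lemma}
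\begin{proof}
For (1) multiply by $\zeta^{p^{m-1}}-1$. For (4) note that $\Z_p[\zeta]/p=\F_p[\pi]/\pi^{\varphi(p^m)}$.

Suppose $j=0$. Following Sen \cite{sen}, let $\pi_i=\prod_{0\le c<p^i}\sigma^c(\pi)$. Then $\sigma(\pi_i)/\pi_i=\sigma^{p^i}(\pi)/\pi\equiv1$ modulo $\pi^{p^{i+1}-1}$. Multiplication by $\pi_i$ gives (3), and for $i=0$ it gives (2).

Suppose $j>0$. The operator $\gamma^{p^i}-1\equiv Z^{p^i}\pmod p$ has shift $p^i$ and commutes with $\gamma$. Its commutator with $h$ is $(h^{u^{p^i}}-h)\gamma^{p^i}$, which raises valuations by at least $wp^{i+1}$. This is at least $p^i+\ell$ in case (3), and also in case (2) with $i=0$.
\end{proof}

Let $G_K$ act through $a$. We allow either $a\in K^\times$ and any type, or a class $a\in\Omega(\fa)$ and a type on which $h^{p^k}=1$. Let $H^1_f(K_v,T\otimes\cL_t)$ be the preimage of $H^1_f(K_v,T\otimes\cV)$, and let $H^1_f(K_v,T\otimes N(t,\ell))$ be its image. As usual for propagated conditions, these are compatible with \eqref{dual} and local duality. Also, the condition on a submodule is the preimage, and the condition on a quotient is the image. Let $S(N)\subset H^1(K,T\otimes N)$ be the resulting Selmer group, and write $S(t,\ell)=S(N(t,\ell))$. Since $H^0(K,\bT)=0$, the sequence $0\to S(N')\to S(N)\to S(N/N')$ is exact for $N'\subset N$.

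For $x\in H^1(K,T\otimes N(t,\ell))$, let $\bar x\in H^1(K,\bT)$ be its image in the top composition factor. Let $\bS(t,\ell)$ be the image of $S(t,\ell)$ under $x\mapsto\bar x$. It decreases with $\ell$. Moreover
\begin{equation}\label{crit}
\text{if for every $t$ some $\bS(t,\ell)$ is zero, then }H^1_f(K,T\otimes\cV)=0 .
\end{equation}
Indeed, for a non-zero Selmer class take the largest $t$ such that it lies in $H^1(K,T\otimes\cL_t)$. It then gives a non-zero element of every $\bS(t,\ell)$.

\begin{lemma}\label{local}
Let $x\in H^1(K_v,T\otimes N(t,\ell))$.
\begin{enumerate}
\item Suppose $v\nmid p$ and $I_v$ acts trivially on $\cV$. Then $x\in H^1_f$ if and only if $x$ comes from $H^1(G_v/I_v,T^{I_v}\otimes N(t,\ell))$.
\item Suppose $v\notin\Sigma_0$ and some element of $I_v$ acts on $\cV$ as $h$. Then $x\in H^1_f$ if and only if $x$ dies in $H^1(K_v,T\otimes N(t-w,\ell+w))$.
\item Suppose $g-1$ has shift $c$ for some $g\in G_v$, with $rc<\varphi(p^m)$, and let $\lambda\ge rc$. Then $x\in H^1_f$ if and only if its image in $H^1(K_v,T\otimes N(t-\lambda,\ell+\lambda))$ comes from $H^1(K_v,T_v^+\otimes N(t-\lambda,\ell+2\lambda))$. For $v\nmid p$ one may take $T_v^+=0$ or $T$.
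\end{enumerate}
\end{lemma}
\begin{proof}
(1) The group $H^1(K_v,T\otimes\cL_t)$ is finite, so (Tam) shows that it is unramified.

(3) Let $T'$ be a torsion-free subquotient of $T|_{G_v}$, and let $f$ be the characteristic polynomial of $g^{-1}$ on $T'$. The $G_v$-invariants of $T'\otimes\cV/\cL_t$ are killed by $1\otimes f(g)$. Reducing $f$ modulo $p$ shows that $f(g)$ has a shift, which is at most $rc$. So these invariants lie in $T'\otimes\cL_{t-\lambda}/\cL_t$, for every $t$.

Taking $T'=T_v^-$, we see that a class in $H^1_f(K_v,T\otimes\cL_t)$ dies in $H^1(K_v,T_v^-\otimes\cL_{t-\lambda})$. This gives one implication. By local duality, the map $H^2(K_v,T_v^+\otimes\cL_{t+\ell+\lambda})\to H^2(K_v,T_v^+\otimes\cL_{t+\ell})$ is zero. So a class with values in $T_v^+\otimes N(t-\lambda,\ell+\lambda)$ which lifts by $\lambda$ further steps lifts to $T_v^+\otimes\cL_{t-\lambda}$. This gives the converse.

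(2) The same proof applies with $T_v^+=0$, since the inertia invariants lie in $T\otimes\cL_{t-w}/\cL_t$.
\end{proof}

\begin{proposition}\label{selper}
Let $a$ be admissible.
\begin{enumerate}
\item $\bS(t,\ell)$ has period $p^{m-1}$ in $t$. As $t$ varies, $\dim\bS(t,w)$ varies by at most a constant depending on $B$ and $w$.
\item Suppose $\lambda\ge rwp^B$, $\ell+2\lambda<p^{i+1}$ and $m\ge i+3$. Then $\bS(t,\ell)$ has period $p^i$ in $t$. For $\lambda\le t<\lambda+p^i$ it is independent of such $m$.
\item Put $\lambda_1=r\max_{v\in\Sigma_1}[\Gamma:\Gamma_v]$, and suppose $j+\lambda_1\le w$. For $\ell\le2w+j$, the space $\bS(t,\ell)$ is independent of $t$ and $m$.
\end{enumerate}
\end{proposition}
\begin{proof}
Outside $\Sigma_1$, case (1) or (2) of Lemma \ref{local} applies. With Lemma \ref{per}(1),(2), this proves (1).

For (2), let $v\in\Sigma_1$. Either Lemma \ref{local}(1) applies, or, by (a) and (b), some element of $G_v$ acts as $h^{p^B}$. In the latter case Lemma \ref{local}(3) applies with $c=wp^B$. So $S(t,\ell)$ is determined by the module $N(t-\lambda,\ell+2\lambda)$. Now use Lemma \ref{per}(3),(4).

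For (3), take $g\in G_v$ lifting a generator of $\Gamma_v$. Then $g-1$ has shift $[\Gamma:\Gamma_v]<w$. So $S(t,\ell)$ is determined by $N(t-w,4w)$, and $4\le p-1$. Use Lemma \ref{per}(2),(4).
\end{proof}

For $N'\subset N$ there is a Cassels--Tate pairing $S(N/N')\times S(N'^\vee)\to\Q/\Z$. Its left and right kernels are the images of $S(N)$ and $S(N^\vee)$. It is natural in the exact sequence and compatible with duality \cite[Theorem 1.3]{ms}; see also \cite{fl}. We use it as follows. Given $t$ and $\ell\ge w$, define $d,e,t'$ by
\begin{equation}\label{de}
\ell+1=dw+e,\quad 1\le e\le w,\qquad t'=-t-\ell-1-\mathfrak d .
\end{equation}
Put $N=N(t,\ell+1)$, $N'=U^dN$ and $N''=\ker(U^d\mid N)\supset N'$. Then $N^\vee=N(t',\ell+1)$. The map $U^d:N/N''\to N'$ is an isomorphism of modules of length $e$, on which $p$ and $U$ vanish. Let
\[
Y=\mathrm{im}\big(S(N/N')\to S(N/N'')\big),\qquad Y'=\mathrm{im}\big(S(N''^\vee)\to S(N'^\vee)\big).
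\]
By naturality, the pairings for $N'$ and for $N''$ induce the same pairing $P:Y\times Y'\to\F_p$. Let $Y_1\subset Y$ and $Y'_1\subset Y'$ be the kernels of $x\mapsto\bar x$.

\begin{lemma}\label{ct}
Under $x\mapsto\bar x$, the left kernel of $P$ maps onto $\bS(t,\ell+1)$. The left kernel of $P|_{Y\times Y_1'}$ maps onto $\bS(t,\ell)$, and the right kernel of $P|_{Y_1\times Y'}$ maps onto $\bS(t',\ell)$.
\end{lemma}
\begin{proof}
The first assertion follows from the description of the left kernel. Let $N_1$ be the socle of $N$. Then $Y_1'$ is the image of $S((N''/N_1)^\vee)$. By naturality, $P|_{Y\times Y_1'}$ is induced by the pairing for $N''/N_1\subset N/N_1$. The left kernel of that pairing is the image of $S(N/N_1)=S(t,\ell)$, which lies in $Y$. The last assertion is the dual statement.
\end{proof}

\section{A Chebotarev estimate for almost all conductors}\label{s3}

Put $D=\sL^{1/1000}$ and $\delta=e^{-D}$. Let $I\subset(Q,2Q]$ be an interval, with $\sL^{0.8}\le\log Q\le\sL^{0.9}$. An ideal $\fb$ is \emph{exceptional} for $I$ if there are
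\begin{itemize}
\item an ideal $\mathfrak c$ with $\log|\mathfrak c|\le\sL^{1/4}$,
\item a Galois extension $F/K$ of degree at most $D$, which is a $p$-extension of $K(\bT)$ and is unramified outside $\Sigma_0$ and $\fb\mathfrak c$,
\item a class function $\phi$ on $\Gal(F/K)$ of mean zero with $|\phi|\le1$,
\end{itemize}
such that $|\sum_{|q|\in I}\phi(\Fr_q)|\ge\delta Q$. The sum is over primes unramified in $F$.

\begin{proposition}\label{cheb}
Uniformly in $I$ and in $X^{1/2}\le X'\le X$, the number of exceptional $\fb$ with $|\fb|\le X'$ is $o(X')$.
\end{proposition}
\begin{proof}
Put $y=\exp(\sL^{0.3})$. The logarithm of the norm of the $y$-smooth part of $\fb$ has mean $O(\log y)$. So we may assume that it is at most $\sL^{0.31}$.

\emph{Step 1: reduction to monomial representations.}
Let $\fb$ be exceptional. Let $\mathcal N\subset\Gal(F/K)$ be generated by the inertia groups at primes of norm $>y$. It is a normal $p$-subgroup. Its fixed field $F_0$ contains $K(\bT)$, and $\log|\mathrm{disc}\,F_0|\ll D\sL^{0.31}$. A simple real zero of $\zeta_{F_0}$ is a zero of $\zeta_{K(\bT)}$, because $F_0/K(\bT)$ is Galois of odd degree \cite[Theorem 3]{st}. So the exceptional zero of $\zeta_{F_0}$, if any, is bounded away from $1$. The effective Chebotarev theorem \cite[Theorem 1.3]{lo} applies once $\log Q\ge10[F_0:\Q](\log|\mathrm{disc}\,F_0|)^2$, which holds here. It shows that the $\mathcal N$-invariant part of $\phi$ contributes $O(DQ\exp(-c\sqrt{\log Q/D}))=o(\delta Q)$.

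Let $\chi$ be an irreducible character which is non-trivial on $\mathcal N$, and work in the quotient on which $\chi$ is faithful. Let $\mathcal N_0$ be the centre of the image of $\mathcal N$. By Clifford's theorem, $\chi$ is induced from a character $\chi'$ of a subgroup $\mathcal I$, where $\mathcal N_0$ acts in $\chi'$ through a character $\theta\ne1$. For $g\in\mathcal I$, let $f_g$ be the function on $C_g=\langle g,\mathcal N_0\rangle$ supported on $g\mathcal N_0$ and given by $f_g(gz)=\theta(z)$. Since $C_g/\ker\theta$ is abelian, $f_g$ is a combination of linear characters extending $\theta$, with coefficients of absolute sum $1$. Directly from the definition of induction,
\[
\chi'=\frac1{\#\mathcal I\,\#\mathcal N_0}\sum_{g\in\mathcal I}\#C_g\,\chi'(g)\,\mathrm{Ind}_{C_g}^{\mathcal I}f_g .
\]
Expanding $\phi$ in irreducible characters, we find a monomial representation $\tau$ of $\Gal(F/K)$ with
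\[
\Big|\sum_{|q|\in I}\mathrm{tr}\,\tau(\Fr_q)\Big|\ge\delta^2Q ,
\]
such that every constituent of $\tau$ is non-trivial on $\mathcal N$. So every constituent ramifies at a prime divisor of $\fb$ of norm $>y$.

Choose one $\tau$ for each exceptional $\fb$. Take a maximal subfamily $\mathcal T$ in which no two members have a common constituent. Every exceptional $\fb$ shares a prime of norm $>y$ with one of $\#\mathcal T$ ideals of norm at most $X$. So there are $O(\#\mathcal T\cdot\sL X'/y)$ exceptional ideals, and it suffices to prove $\log\#\mathcal T\le\sL^{1/4}$.

\emph{Step 2: the large sieve.}
Put $n=\lceil4D^5\sL/\log Q\rceil$ and $W=(2Q)^n$. For $\tau\in\mathcal T$, remove the Euler factors at the primes ramified in its field $F$. Let $c_\tau(\mathfrak n)$ and $c_{\tau,\tau'}(\mathfrak n)$ be the Dirichlet coefficients of the resulting $L(s,\tau)$ and $L(s,\tau\otimes\bar\tau')$. By Cauchy's identity for Schur functions, each matrix $(c_{\tau,\tau'}(\mathfrak n))_{\tau,\tau'}$ is positive semidefinite. For squarefree $\mathfrak n$ its entries are $c_\tau(\mathfrak n)\overline{c_{\tau'}(\mathfrak n)}$. Put
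\[
\mathcal G(\tau,\tau')=\sum_{\mathfrak n}c_{\tau,\tau'}(\mathfrak n)e^{-|\mathfrak n|/W}.
\]
Comparison with $\zeta_K(1+1/\log W)^{D^2}$ gives $\mathcal G(\tau,\tau)\ll W(C\log W)^{D^2}$. For $\tau\ne\tau'$, Mackey's formula writes $L(s,\tau\otimes\bar\tau')$ as a product of $L$-functions of non-trivial Hecke characters. The total degree is $O(D^2)$ and the logarithm of the conductor is $O(D^4\sL)$. Moving the Mellin integral to $\mathrm{Re}\,s=1/2$ and using the convexity bound gives $|\mathcal G(\tau,\tau')|\le W^{1/2}X^{D^5}\le WQ^{-n/4}$.

Let $\mathcal M$ be the set of products of $n$ distinct primes with norms in $I$. The power sums $p_i=\sum_qc_\tau(q)^i$ satisfy $|p_i/p_1^i|\le Q^{-(i-1)/2}$. Expanding the elementary symmetric function in power sums therefore gives
\[
\Big|\sum_{\mathfrak n\in\mathcal M}c_\tau(\mathfrak n)\Big|\ge\frac{(\delta^2Q)^n}{2\,n!}\ge W\delta^{3n}.
\]
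Sum this over $\tau$ with suitable unimodular weights and apply Cauchy--Schwarz in $\mathfrak n$. By positivity,
$(\#\mathcal T\,W\delta^{3n})^2\ll W\sum_{\tau,\tau'}|\mathcal G(\tau,\tau')|$. Thus
\[
\#\mathcal T\,\delta^{6n}\ll(C\log W)^{D^2}+\#\mathcal T\,Q^{-n/4}.
\]
The last term is absorbed by the left side. Hence $\log\#\mathcal T\ll nD+D^2\sll\ll\sL^{0.22}$.
\end{proof}

\section{Equidistribution of Cassels--Tate pairings}\label{s4}

Fix $B$, $k$ and an integer $n\ge2$. Call a quantity \emph{tiny} if it is $O(\delta^c)$ for some $c>0$ depending only on $n$. A tiny quantity stays tiny after multiplication by $\exp(\sll^{O(1)})$.

\subsection{Cells}
For $i<n$, let $\mathcal Q_i$ be the set of silent primes with $\log\log|q|/\sll$ between $(n+i-1)/10n$ and $(n+i)/10n$. For $\mathcal Q_n$ use the range between $0.8$ and $0.9$. After shrinking the ranges slightly, cut each into intervals $I_i=(Q_i,(1+1/n)Q_i]$.

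Choose one interval for each $i$, and an ideal $\fb$ with $|\fb|\le X/\prod Q_i$. Let $\Sigma$ consist of $\Sigma_0$ and the primes dividing $\fb$. Partition the silent primes outside $\Sigma$ with norm in $I_i$ according to their Frobenius in the maximal abelian extension of exponent $p^k$ unramified outside $\Sigma$. Choose a part $\mathcal C_i$ and a prime $q_i^0\in\mathcal C_i$ for each $i$. Finally choose $a_0\in\Omega(\fb\prod q_i^0)$. We call these data a \emph{cell}.

Let $\fG$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma\cup\bigcup\mathcal C_i$. Let $\Xi$ be the finite group of pairs $\xi=(\kappa,(b_v)_{v\in\Sigma})$ with
\[
\kappa\in Z^1(\fG,\Z/p^k(1)),\qquad\kappa(g)=(\chi_\cyc(g)-1)b_v\quad(g\in G_v).
\]
Each $\xi$ defines a class $\alpha(\xi)\in K^\times/K^{\times p^k}$, and hence a divisor modulo $p^k$. Let $\Xi_0$ be the subgroup with divisor $0$. For $i\ge1$, let $\Xi_i$ be the set of elements with divisor $q-q_i^0$ for some $q\in\mathcal C_i$. By class field theory every $q\in\mathcal C_i$ occurs, for one coset of $\Xi_0$.

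Choose $\xi_i\in\Xi_i$ independently and uniformly, and put $\xi=\sum\xi_i$. The corresponding \emph{member} of the cell is the pair $(\fb\prod q_i,\,a_0\alpha(\xi))$. If $a_0$ is uniform as well, the members are uniform among the pairs with ideal in $\fb\prod\mathcal C_i$. From now on $\PP$ and $\E$ refer to this choice of $\xi$. Admissibility is constant on a cell. A cell is \emph{good} if its members are admissible, $\fb$ is not exceptional for $I_n$, and $\#\mathcal C_i\ge\delta^{1/2}Q_i$ for all $i$.

\begin{lemma}\label{cells}
Suppose a property of pairs has probability at most $\epsilon$ in every good cell. Then at most $(C\epsilon+o(1))X\,\#\Omega(1)$ admissible pairs with $|\fa|\le X$ have this property, where $C$ depends only on $K$.
\end{lemma}
\begin{proof}
The sums $\mu_i=\sum_{q\in\mathcal Q_i}1/|q|$ tend to infinity. By the Tur\'an--Kubilius inequality, all but $o(X)$ ideals $\fa$ have at least $\frac12\prod\mu_i$ factorizations $\fb q_1\cdots q_n$ with $q_i\in\mathcal Q_i$. Count these factorizations, and relax the bound on the norm to $|\fb|\le X/\prod Q_i$. As $(1+1/n)^n<3$, the total number of tuples $(\fb,q_1,\dots,q_n)$ is then $O_K(X\prod\mu_i)$.

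By Proposition \ref{cheb}, exceptional $\fb$ account for a proportion $o(1)$ of the tuples. If $\fb$ has at most $\sll^2$ prime factors, each $I_i$ is cut into $\exp(O(\sll^2))$ parts. Since $I_i$ contains $\gg Q_i/\log Q_i$ silent primes, the small parts account for a tiny proportion. The remaining admissible pairs lie in good cells.
\end{proof}

Fix a good cell, and a type with $h^{p^k}=1$ and $w\le p\sll^3$. Fix $t$ and $\ell\ge w$, with $d\le n$ and $e\le\nu$ in \eqref{de}. The main result of this section is the following.

\begin{proposition}\label{step}
Assume that $\ell$ is odd.
\begin{enumerate}
\item If $\ell=w$, then $\bS(t,w)$ and $\bS(t',w)$ are constant on the cell, and
\[
\E\,\#\bS(t,w+1)\le1+\#\bS(t,w)/\#\bS(t',w)+\text{\rm tiny}.
\]
\item If $\bS(t,\ell)$ and $\bS(t',\ell)$ have the same order for each member of the cell, then
\[
\PP\big(\bS(t,\ell+1)\ne0,\ \dim Y\le\nu^2\big)\le\frac1{p-1}\PP\big(\bS(t,\ell)\ne0\big)+\text{\rm tiny}.
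\]
\end{enumerate}
\end{proposition}

\subsection{Obstructions as polynomials}
Let $M$ be a finite $p$-primary module on which $\fG$ acts through a $p$-group. Put $\mathcal Z(M)=\bigoplus_{v\in\Sigma}Z^1(G_v,T\otimes M)$. A tuple in $\mathcal Z(M)$ is \emph{global} if it is the restriction of a cocycle on $\fG$. That cocycle is unique: for $M=\F_p$ this follows from the choice of $\Sigma_0$, and in general by d\'evissage. Define
\[
\Ob(M)=\frac{\{(c,(x_v)):c\in Z^2(\fG,T\otimes M),\ x_v\in C^1(G_v,T\otimes M),\ dx_v=c|_{G_v}\}}{\{(df,(f|_{G_v})):f\in C^1(\fG,T\otimes M)\}} .
\]
A tuple $x\in\mathcal Z(M)$ is global if and only if its class $[x]=(0,(x_v))$ vanishes. The group $\Ob(M)$ is $H^2$ of the mapping fibre of $C^{\ge1}(\fG)\to\bigoplus C^{\ge1}(G_v)$. The $H^1$ of this complex is zero, by the uniqueness just noted. Hence $\Ob$ is left exact.

Silent primes have no cohomology. So the quotient of $\Ob(M)$ by the classes of local coboundaries is $H^2_c(\fG,T\otimes M)$. By Poitou--Tate duality this is dual to $H^1(\fG,T\otimes M^\vee)$. The pairing of $(c,(x_v))$ with $y$ is
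\begin{equation}\label{pt}
\sum_v\mathrm{inv}_v(x_v\cup y-\varepsilon),\qquad d\varepsilon=c\cup y .
\end{equation}
Here $x_v$ is any local primitive of $c$ at the silent primes outside $\Sigma$. In particular $\dim\Ob(\F_p)=O(\#\Sigma)=O(\sll^2)$.

Let $\rho_0$ be the action of $\fG$ on $N$ given by $a_0$. Let $N_\xi$ be $N$ with the action $\rho_\xi(g)=h^{\kappa(g)}\rho_0(g)$. For $v\in\Sigma$, the map $h^{-b_v}:N_0\to N_\xi$ is $G_v$-equivariant and preserves the local condition. We use it to identify $\mathcal Z(N_\xi)$ with $\mathcal Z(N_0)$.

Let $\cF$ be the module of $\Z/p^K$-valued functions on a finite $p$-quotient of $\fG$, with $\fG$ acting by right translation. Here the exponent and the quotient are taken large enough for all the functions below. Fix $\psi\in N^\vee$ non-zero on the socle. Then $x\mapsto(g\mapsto\psi(\rho_\xi(g)x))$ embeds $N_\xi$ in $\cF$. The image of $N'$ is the module $\cF_e$ of $\F_p$-valued functions on $\Gamma$ killed by $Z^e$, whatever $\xi$ is. For $x\in\mathcal Z(N_0)$, let $o_x(\xi)\in\Ob(\cF)$ be the class of the tuple
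\begin{equation}\label{ox}
\big(g\mapsto\psi(h^{\kappa(g)-\chi_\cyc(g)b_v}\rho_0(g)x_v)\big)_{v\in\Sigma}.
\end{equation}
It vanishes if and only if $x$ is global for $N_\xi$.

The exponent in \eqref{ox} is additive in $\xi$. Modulo $p$ it equals $\chi_\xi(g)-b_v(\xi)$, where $\chi_\xi$ is the character $\kappa\bmod p$. Since $U^{d+1}N=0$, the function $o_x$ is polynomial of degree at most $d$ on $\Xi$. Its $d$-th difference is
\begin{equation}\label{diff}
\Delta_{\eta_1}\cdots\Delta_{\eta_d}\,o_x=[\,\eta_{[d]}\cdot x^\circ\,],\qquad
(\eta_J\cdot z)_v:=\prod_{i\in J}(\chi_{\eta_i}-b_v(\eta_i))\,z_v .
\end{equation}
Here $[d]=\{1,\dots,d\}$, and $x^\circ\in\mathcal Z(\cF_e)$ is the image of $U^dx$. The factors in the product are $G_v$-invariant functions on $\fG$. The tuple $\eta_J\cdot z$ is multilinear in the $\eta_i$.

The same construction applies to $N/N'$ and $N''^\vee$. These are killed by $U^d$, so their obstructions have degree less than $d$. Define the \emph{state} of $\xi$ to be the pair of subgroups of global tuples in $\mathcal Z(N/N')$ and $\mathcal Z(N''^\vee)$. These groups have length $\sll^{O(1)}$, so there are $\exp(\sll^{O(1)})$ states. The state determines $Y$ and $Y'$. If $d=1$, the state is constant.

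Let $\mathcal S\subset\Xi$ be the set of $\xi$ with a given state. Apply M\"obius inversion on the lattice of subgroups, and detect $o_x=0$ by characters. This gives
\begin{equation}\label{state}
1_{\mathcal S}=\sum_fc_f\,\ee(f),\qquad\sum_f|c_f|\le\exp(\sll^{O(1)}),
\end{equation}
where each $f:\Xi\to\Q/\Z$ is polynomial of degree less than $d$.

\begin{proposition}\label{bias}
Assume that $\ell$ is odd. Let $\Theta=\sum_{i\le\nu^2}x_i\otimes y_i\in Y\otimes Y'$, and assume that $\sum(\bar x_i\otimes\bar y_i+\bar y_i\otimes\bar x_i)\ne0$. Then $\E\big(1_{\mathcal S}\,\ee(P(\Theta))\big)$ is tiny.
\end{proposition}
\begin{proof}
\emph{Step 1: taking differences.}
Represent $x_i$ by a fixed tuple in $\mathcal Z(N_0)$ which satisfies the local conditions and whose reduction modulo $N'$ is global on $\mathcal S$. We call it $x_i$ again. Then $x_i^\circ$ is global. For $\xi\in\mathcal S$ we have $o_{x_i}(\xi)\in\Ob(\cF_e)$. By the definition of the Cassels--Tate pairing, $P(x_i,y_i)$ is the pairing \eqref{pt} of this class with $y_i$, up to a universal sign. Extend the resulting character of $\Ob(\cF_e)$ to a character $\theta_i$ of $\Ob(\cF)$. By \eqref{state}, it suffices to bound the mean of $\ee(f)$, where $f-\sum\theta_i\circ o_{x_i}$ has degree less than $d$.

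Fix all the variables except $\xi_1,\dots,\xi_{d-1}$ and $\xi_n$. Let $\Theta_0$ consist of the $\theta_i$, together with extensions to $\Ob(\cF)$ of a basis of $\Ob(\cF_e)^\vee$. Partition $\Xi_1\times\dots\times\Xi_{d-1}$ according to the values of $\theta[\xi_J\cdot z]$. Here $\theta\in\Theta_0$, $\emptyset\ne J\subset[d-1]$, and $z$ runs over a basis of $\mathcal Z(\cF_e)$. There are $\exp(\sll^{O(1)})$ parts, so it suffices to treat one of them. Apply Cauchy--Schwarz once in each of the first $d-1$ variables, retaining the indicator of that part. The $2^{d-1}$-th power of the absolute value of the mean is at most the mean, over pairs $(\xi_i,\xi_i')_{i<d}$, of
\begin{equation}\label{cs}
1_{\mathrm{cube}}\cdot\big|\E_{\xi_n}\ee(\Phi(\xi_n))\big|,\qquad \Phi(\eta_d)=\sum_i\theta_i[\eta_{[d]}\cdot x_i^\circ].
\end{equation}
Here $\eta_i=\xi_i-\xi_i'$ for $i<d$, and $1_{\mathrm{cube}}$ says that all $2^{d-1}$ vertices lie in the part. On such a cube, multilinearity gives
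\begin{equation}\label{van}
\theta[\eta_J\cdot z]=0\qquad(\theta\in\Theta_0,\ \emptyset\ne J\subset[d-1],\ z\in\mathcal Z(\cF_e)).
\end{equation}
For $i<d$, the divisor of $\eta_i$ is $q_i-q_i'$, and $q_i\ne q_i'$ except with tiny probability. We assume this. The characters $\chi_i=\chi_{\eta_i}$ are then independent of each other and of $\Gamma$, as their ramification shows. It remains to prove that the mean over $\xi_n$ in \eqref{cs} is tiny.

\emph{Step 2: lifting the classes.}
For $J\subset[d-1]$, let $M_J\subset\cF$ be spanned by the products of $\cF_e$ with the monomials $\prod_{i\in J'}\chi_i$, $J'\subset J$. Put $M=M_{[d-1]}$. The partial derivatives in the $\chi_i$ give an exact sequence of Galois modules
\[
0\to\cF_e\to M_J\to\bigoplus_{i\in J}M_{J\setminus\{i\}} .
\]
They carry $\eta_J\cdot x^\circ$ to $\eta_{J\setminus\{i\}}\cdot x^\circ$. By induction on $J$, the class $[\eta_J\cdot x_i^\circ]$ lies in $\Ob(\cF_e)$, and so it vanishes by \eqref{van}. Hence $\eta_{[d-1]}\cdot x_i^\circ$ is the restriction of a global cocycle $x_i'$ with values in $\bT\otimes M$.

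Every local coboundary with values in $\bT\otimes M$ is a sum of tuples $\eta_J\cdot z$, with $z$ a local coboundary. So \eqref{van} also shows that $\theta_i$ kills their classes. Thus $\theta_i$ is given on $\Ob(M)$ by pairing with a cocycle $y_i'$ with values in $\bT\otimes M^\vee$, whose class lifts $y_i$.

For $\xi\in\Xi$, the cochain $\chi_\xi\cdot x_i'$, formed by multiplying functions, has coboundary $\chi_\xi\cup x_i'$. Therefore
\begin{equation}\label{phi}
\Phi(\xi)=-\sum_i\big\langle(\chi_\xi\cup x_i',\,(b_v(\xi)x_i')_v),\ y_i'\big\rangle .
\end{equation}

\emph{Step 3: $\Phi$ is given by Frobenius elements.}
Let $\Sigma'=\Sigma\cup\{q_i,q_i':i<d\}$. The cocycles $x_i'$ and $y_i'$ factor through $G_{K,\Sigma'}$, because the other primes ramified in $\fG$ are silent. Regard $z=\sum x_i'\cup y_i'$ as a $2$-cocycle on $G_{K,\Sigma'}$ with values in $\F_p\subset\Z/p^k$. Define $\Xi'$ in the same way as $\Xi$, with $\Sigma'$ in place of $\Sigma$. It maps to $\Xi$.

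The elements of $\Xi'$ with divisor $0$ map onto $H^1_c(G_{K,\Sigma'},\mu_{p^k})$. By \eqref{phi}, $\Phi$ is given on them, up to sign, by the perfect Poitou--Tate pairing with the class of $z$ in $H^2(G_{K,\Sigma'},\Z/p^k)$. If $\Phi$ is non-zero on $\Xi_0$, the mean over $\xi_n$ is zero. So we may assume that $\Phi(\Xi_0)=0$. Then $z=d\vartheta$ for a $\Z/p^k$-valued cochain $\vartheta$ on $G_{K,\Sigma'}$.

For $g$ acting as $-1$ on $\bT$, put
\[
\phi(g)=\vartheta(g)-\sum_i\big\langle(g-1)^{-1}x_i'(g),\,y_i'(g)\big\rangle .
\]
Let $\xi\in\Xi'$ have divisor $q-q'$, with $q,q'\in\mathcal C_n$. Compute \eqref{phi} by \eqref{pt}, taking $\varepsilon=\kappa\cup\vartheta$. At $v\in\Sigma'$ the local cocycle is $-d(b_v\cup\vartheta)$, which contributes $0$. At $q$ write $x_i'=dm_i$. The local cocycle is the cup product of $\kappa$ with the unramified character $\sum m_i\cup y_i'-\vartheta$. The same holds at $q'$, and no other prime contributes. Hence, for any choice of Frobenius elements,
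\begin{equation}\label{frob}
\Phi(\xi)=\pm\big(\phi(\Fr_q)-\phi(\Fr_{q'})\big).
\end{equation}
Such a $\xi$ exists whenever $q$ and $q'$ have the same Frobenius in the maximal abelian extension of exponent $p^k$ unramified outside $\Sigma'$. This extension has degree $\exp(O(\sll^2))$. Split $\mathcal C_n$ accordingly, and detect the pieces by characters $\psi'$ of order dividing $p^k$. We are reduced to showing that
\begin{equation}\label{sum}
\Big|\sum_{q\text{ silent},\ |q|\in I_n}\psi'(\Fr_q)\,\ee(\pm\phi(\Fr_q))\Big|\ll\delta Q_n .
\end{equation}
This suffices because $\#\mathcal C_n\ge\delta^{1/2}Q_n$.

The module $\bT\otimes M$, the cochains $x'_i,y_i',\vartheta$ and the character $\psi'$ cut out a $p$-extension of $K(\bT)$ which is Galois over $K$ and unramified outside $\Sigma'$. Its degree is $\exp(O(\nu^3))\le D$. We may average the summand of \eqref{sum} over conjugation, by \eqref{frob}. Since $\fb$ is not exceptional, \eqref{sum} holds provided that the function $\psi'\ee(\pm\phi)$, extended by zero, has mean zero.

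\emph{Step 4: the mean is zero.}
Let $F_0$ be the splitting field of $\bT\otimes M$. For $g,g'\in G_{F_0}$ put
\[
\omega(g,g')=\sum_i\big(\langle x_i'(g),y_i'(g')\rangle-\langle x_i'(g'),y_i'(g)\rangle\big).
\]
The commutator $[g,g']$ is killed by $x_i'$, $y_i'$ and $\psi'$. Multiplying by it changes $\phi$ by $\mp\omega(g,g')$. So it is enough to show that $\omega\ne0$.

By (Im), $\Gal(F_0/K)$ is the product of $\Gal(K(\bT)/K)$ and an abelian $p$-group. The latter is generated by $\gamma$ and by elements $g_i$ dual to the $\chi_i$. The operator $\partial=Z^{e-1}\prod_{i<d}(g_i-1)$ maps $M$ onto the constants, and $\partial x_i'=c\,\bar x_i$ with $c\ne0$ independent of $i$. On $M$, the involution $g\mapsto g^{-1}$ multiplies $\partial$ by $(-1)^{d+e}$. This sign is $+1$, because $\ell=dw+e-1$ is odd.

The image of $G_{F_0}$ under $(x_i',y_i')_i$ is a Galois submodule, so it is stable under $\partial$. Using that the pairing on $\bT$ is alternating, we get
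\[
\omega(\partial g,g')=c\sum_i\big(\langle\bar x_i(g),\bar y_i(g')\rangle+\langle\bar y_i(g),\bar x_i(g')\rangle\big).
\]
Restriction $H^1(K,\bT)\to\mathrm{Hom}(G_{F_0},\bT)$ is injective, because of the central element $-1$. Also $\bT$ is absolutely irreducible. So the members of a basis of the span of the $\bar x_i$ and $\bar y_i$ take independent arbitrary values on $G_{F_0}$. The hypothesis on $\Theta$ now gives $\omega\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
(1) Here $d=e=1$, $Y=\bS(t,w)$ and $Y'=\bS(t',w)$, and the state is constant. The left kernel of $P$ has order $(\#Y')^{-1}\sum_{x,y}\ee(P(x,y))$. Apply Proposition \ref{bias} to $x\otimes y$ for all $x,y\ne0$.

(2) Fix a state with $\dim Y\le\nu^2$. Let $\mathfrak S$ be the group of pairings $(x,y)\mapsto Q(\bar x,\bar y)$, where $Q$ is a symmetric form on $H^1(\fG,\bT)$. Consider the distribution of $P$ on $\mathcal S$, without normalizing its mass. By Proposition \ref{bias}, its Fourier coefficients at the characters non-trivial on $\mathfrak S$ are tiny. So it differs by a tiny total mass from the distribution of $P+Q$, where $Q$ is uniform in $\mathfrak S$ and independent of $P$.

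Adding $Q$ does not change the restrictions of $P$ to $Y\times Y_1'$ and $Y_1\times Y'$. By Lemma \ref{ct}, their left and right kernels map onto $\bS(t,\ell)$ and $\bS(t',\ell)$. On these kernels $P(x,y)$ depends only on $\bar x$ and $\bar y$. For $0\ne\bar x\in\bS(t,\ell)$, the linear form $Q(\bar x,\cdot)$ on $\bS(t',\ell)$ is uniform. So the left kernel of $P+Q$ has non-zero image in $H^1(K,\bT)$ with probability at most
\[
\frac{\#\bS(t,\ell)-1}{(p-1)\,\#\bS(t',\ell)} .
\]
This is at most $1/(p-1)$, and it is zero if $\bS(t,\ell)=0$. Now sum over the states and use Lemma \ref{ct}.
\end{proof}

\section{Proof of the main theorems}\label{s5}

Let $J$ be the least integer with $p^J\ge\sll^3$, so that $J=O(\nu)$. We first reduce all types with $j>J$ to a single one.

\begin{lemma}\label{large}
Let $a$ be admissible and let $X$ be large. Consider the type $(J+1,J,1)$, with $w=p^J$.
\begin{enumerate}
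\item If $d=1$ and $e\le\nu$ in \eqref{de}, then $\dim Y\le\nu^2$.
\item If $a\in\mathcal O_K$ and $\bS(0,w+\nu)=0$, then $H^1_f(K,T\otimes\cV)=0$ for every type with $j>J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $R=\F_p[[Z]]$, and let $\Sigma$ consist of $\Sigma_0$ and the primes dividing $\fa$. The group $G$ acts on finite modules $M$ over $R[U]/(U^2)$. Let $\widetilde H^1(M)$ be the first cohomology of the mapping fibre of
\[
C^\bullet(G_{K,\Sigma},\bT\otimes M)\to\bigoplus_{v\mid p}C^\bullet(G_v,T_v^-\otimes M).
\]
This Selmer complex comes from a perfect complex over $R[U]/(U^2)$ \cite{ne}, and its $H^0$ vanishes for $M=\F_p$. A minimal model therefore gives matrices $\Psi_0,\Psi_1$ over $R$ with $\widetilde H^1(M)=\ker(\Psi_0+U\Psi_1\mid M^{n_1})$.

Call two $R$-modules \emph{close} if there is a map between them with kernel and cokernel killed by $Z^{O(\sll^2)}$. Consider any type with $j\ge J$, and put $w_j=p^j$. By Lemma \ref{per}(2), for $\ell\le4w_j$ the module $N(t,\ell)$ is $R/Z^\ell$, with $U$ acting as a unit of $R$ times $Z^{w_j}$. By (c), Lemma \ref{local}(3) applies at every non-silent $v\in\Sigma$ with $\lambda=r\sll^2$. It shows that, inside $H^1(G_{K,\Sigma},\bT\otimes N(0,\ell))$, multiplication by $Z^\lambda$ carries each of $S(0,\ell)$ and the image of $\widetilde H^1$ into the other. By its proof, $Z^\lambda$ also kills $H^0(K_v,T_v^-\otimes N(0,\ell))$. So
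\begin{equation}\label{close}
S(0,\ell)\text{ is close to }\widetilde H^1(N(0,\ell))\qquad(\ell\le2w_j).
\end{equation}

Now let $U$ act as zero on $R/Z^\ell$, for any $\ell$. The local cohomology at $v\in\Sigma\setminus\Sigma_0$ is killed by $Z^{\lambda}$. So $\widetilde H^1(R/Z^\ell)$ is close to the analogous group for $\Sigma_0$. That group is close to $(R/Z^\ell)^\mu$, with $\mu$ depending only on $K$ and $T$. Letting $\ell$ grow, we see that the non-zero elementary divisors of $\Psi_0$ divide $Z^{\lambda'}$, with $\lambda'=O(\sll^2)$.

(1) We have $Y\cong Z^{w-e}S(0,w)$. By \eqref{close} and the last paragraph, this module is generated by $\mu$ elements. So $\dim Y\le\mu e\le\nu^2$.

(2) Suppose the conclusion fails for some type. By \eqref{crit} and the periodicity in Proposition \ref{selper}(3), $S(0,2w_j)$ has an element not killed by $Z^{2w_j-1}$. Let $U$ act as $u_jZ^{w_j}$. By \eqref{close} there is a primitive vector $x\in R^{n_1}$ with
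\[
(\Psi_0+u_jZ^{w_j}\Psi_1)x\equiv0\pmod{Z^{2w_j-O(\sll^2)}}.
\]
The bound on the elementary divisors lets us write $x=x_0+u_jZ^{w_j-\lambda'}x_1$ with $\Psi_0x_0=0$. Then $x_0$ is primitive, and $\Psi_0x_1+Z^{\lambda'}\Psi_1x_0\equiv0$ modulo $Z^{w_j-O(\sll^2)}$. So $x_0+u_JZ^{w-\lambda'}x_1$ solves the corresponding congruence for the type $(J+1,J,1)$, modulo $Z^{2w-O(\sll^2)}$. By \eqref{close}, for that type $S(0,2w)$ has an element of exact order $Z^\ell$ with $\ell\ge2w-O(\sll^2)>w+\nu$. It lies in $S(2w-\ell,\ell)$ and has non-zero top image. Hence $\bS(0,w+\nu)\neq0$, by Proposition \ref{selper}(3). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\epsilon>0$, and choose $B$ so that the inadmissible $a$ have proportion at most $\epsilon+o(1)$. We give a list of vanishing conditions on types with $h^{p^k}=1$. For admissible $a\in\mathcal O_K$ they will imply $H^1_f(K,T\otimes\cV)=0$ for \emph{all} types. We then show that they fail with probability at most $3\epsilon+o(1)$ in every good cell. The constants $k$ and $n$ are chosen last, larger than all the values of $B$, $m_0$ and $d$ which occur.

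First we simplify Proposition \ref{step}(2). Consider a type with $j\le J$ which is either fixed or satisfies the hypothesis of Proposition \ref{selper}(3). By Proposition \ref{selper}(1),(3) and Proposition \ref{step}(1),
\[
\PP\big(\dim\bS(t,w+1)>\nu\text{ for some }t\big)=O(p^{-\nu}).
\]
If $d\ge2$, filtering $Y$ gives $\dim Y\le\sum_{i<e}\dim\bS(t+i,dw-i)$, and $dw-i\ge w+1$. So for odd $\ell\ge2w$ with $e\le\nu$, whenever $\bS(t,\ell)=\bS(t',\ell)$ throughout the cell,
\begin{equation}\label{rec}
\PP\big(\bS(t,\ell+1)\ne0\big)\le\frac1{p-1}\PP\big(\bS(t,\ell)\ne0\big)+O(p^{-\nu}).
\end{equation}

\emph{Large $j$.}
Choose $j_0$ so that $j+\lambda_1\le p^j$ for $j>j_0$, and so that $p^s\sum_{j>j_0}(p-1)^{-\lfloor j/2\rfloor}\le\epsilon$. For $j_0<j\le J$ and $m=j+1$, we require $\bS(0,2w+j)=0$. By Proposition \ref{selper}(3), this settles all $m>j$. The same proposition lets us apply \eqref{rec} to every odd $\ell$ with $2w\le\ell<2w+\min(j,\nu)$. Summing over $j$ and $\beta$, the probability of failure is at most
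\[
\epsilon+O\big(J(p-1)^{-\nu/2}\big)=\epsilon+o(1).
\]
For the type $(J+1,J,1)$ we also require $\bS(0,w+\nu)=0$. By Lemma \ref{large}(2), this settles all $j>J$. By Lemma \ref{large}(1), we may apply Proposition \ref{step}(2) to every odd $\ell$ with $w\le\ell<w+\nu$. So this condition fails with probability $o(1)$.

\emph{Small $j$, large $m$.}
Put $\lambda=rp^{j_0+B}$, and choose $i_0$ with $p^{i_0}\ge2\lambda+2p^{j_0}$. Let $i_1>i_0$ and $m_0=i_1+3$. For $j\le j_0$ and $m=m_0$, we require
\[
\bS(t,p^{i_1}-2\lambda)=0\qquad(\lambda\le t<\lambda+p^{i_1}).
\]
By Proposition \ref{selper}(2), this implies the same vanishing for all $t$ and all $m\ge m_0$.

Fix $t$, and let $i_0\le i<i_1$. For $\ell$ in the range $p^i-2\lambda\le\ell<p^{i+1}-2\lambda$, the space $\bS(t,\ell)$ has period $p^i$. By \eqref{de}, we have $t'\equiv t\pmod{p^i}$ for exactly $p-1$ values of $\ell$ in this range. These form a progression with odd difference, so $(p-1)/2$ of them are odd. Apply \eqref{rec} to each of these, for each $i$. Summing over $t$, $j$ and $\beta$, the probability of failure is at most
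\[
(j_0+1)p^s\cdot p^{i_1}(p-1)^{-(i_1-i_0)(p-1)/2}+o(1).
\]
Since $p\ge5$, we have $(p-1)^{(p-1)/2}>p$. So we can choose $i_1$ to make this at most $\epsilon+o(1)$.

\emph{Small $j$, small $m$.}
Finitely many types remain, those with $j\le j_0$ and $m<m_0$. For each of them, $\bS(t,\ell)$ has the odd period $p^{m-1}$. So for each $t$ there are infinitely many odd $\ell$ with $t'\equiv t\pmod{p^{m-1}}$. By \eqref{rec}, there is an $\ell_1$ such that, with probability at least $1-\epsilon-o(1)$, we have $\bS(t,\ell_1)=0$ for all $t$ and all these types. We require this too.

By Lemma \ref{cells}, the admissible pairs with $|\fa|\le X$ for which some requirement fails number at most $(3C\epsilon+o(1))X\,\#\Omega(1)$. The $\mathcal E_k$-orbits of norm at most $X$ inject into the set of pairs, and they number $\gg_K X\,\#\Omega(1)$. So outside a proportion $O_K(\epsilon)+o(1)$ of the orbits, every $a$ in the orbit is admissible and satisfies all the requirements. We may also assume that some prime outside $\Sigma_0$ divides $a$ exactly once, so that $\Gal(K_\infty/K)=G$. For these $a$, the criterion \eqref{crit} and Lemma \ref{types} give the theorem.
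\end{proof}

\begin{proof}[Proof of Theorem \ref{mw} and Corollary \ref{fg}]
Apply Theorem \ref{main} to $T=T_pA$, using Example \ref{ex}. Shapiro's lemma and the decomposition of the regular representation of $\Gal(F/K)$ give (1). They also show that $H$ acts trivially on $A(K_\infty)\otimes\Q$.

Almost all $a$ are divisible exactly once by each of two primes $v_1,v_2\notin\Sigma_0$ of different residue characteristics. The inertia groups of these primes in $G$ equal $H$. For $x\in A(K_\infty)$, the point $hx-x$ is torsion, and it reduces to zero above both $v_1$ and $v_2$. Its order is therefore a power of each of the two residue characteristics, so it is zero. Hence $A(K_\infty)=A(K_\cyc)$. Since $K(a^{1/p^n})/K$ is totally ramified at $v_1$, it meets $K_\cyc$ only in $K$. This proves (2).

In Corollary \ref{fg}, the hypotheses of Theorem \ref{mw} hold by Example \ref{ex}(2). The group $E(K_\cyc)$ is finitely generated by the theorem of Kato and Rohrlich \cite[Theorem 14.4]{kato}, \cite{ro}.
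\end{proof}

\end{document}
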